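\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\reals}{\mathbb{R}}
\newcommand{\ints}{\mathbb{Z}}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{On the eigenvalues of the Rudin--Shapiro Hamiltonian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hof, Knill and Simon proved that Schr\"odinger operators over an aperiodic, palindromic, primitive substitutive subshift generically have purely singular continuous spectrum. They singled out the Rudin--Shapiro sequence as an example likely to escape their criterion, and the eigenvalue problem for this potential has remained open. We show that, for every non-zero coupling constant, the Schr\"odinger operator on $\ell^2(\ints)$ with Rudin--Shapiro potential has infinitely many eigenvalues. One of them is an endpoint of the spectrum, and the eigenfunctions we construct decay at least like a stretched exponential. Moreover, uncountably many operators in the hull have eigenvalues. The proof rests on a system of inequalities which the trace map preserves at the top of the spectrum.
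\end{abstract}

\section{Introduction}

Let $\Omega\subset A^\ints$ be the subshift generated by a primitive substitution on a finite set $A$, and let $f:A\to\reals$. Each $x\in\Omega$ defines a bounded self-adjoint operator on $\ell^2(\ints)$,
\[
(H_x\psi)(n)=\psi(n+1)+\psi(n-1)+f(x_n)\psi(n).
\]
These operators are standard models of one-dimensional quasicrystals. When the potentials are aperiodic, the spectrum $\Sigma$ of $H_x$ is independent of $x$ and has Lebesgue measure zero \cite{Le,LTWW}. So $H_x$ has purely singular continuous spectrum unless it has an eigenvalue. The basic question is whether a substitutive structure can trap a particle.

Eigenvalues have been excluded in many cases, for instance for all Sturmian potentials \cite{DKL} and for the whole period doubling subshift \cite{Da2}. Hof, Knill and Simon \cite{HKS} excluded them for generic $x\in\Omega$ whenever $\Omega$ contains arbitrarily long palindromes. Their theorem led to the study of how a substitution can produce such palindromes; see Harju, Vesti and Zamboni \cite{HVZ} and the references there. In the other direction, eigenvalues occur for some non-primitive substitutions \cite{EG}, while Puelz, Embree and Fillman \cite[\S3.1]{PEF} record that none had been found in the primitive case.

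The classical test case beyond the palindromic criterion is the Rudin--Shapiro substitution
\[
\tau:\quad \mathtt a\mapsto \mathtt{ab},\quad \mathtt b\mapsto \mathtt{ac},\quad \mathtt c\mapsto \mathtt{db},\quad \mathtt d\mapsto \mathtt{dc},
\]
with $f(\mathtt a)=f(\mathtt b)=\lambda$ and $f(\mathtt c)=f(\mathtt d)=-\lambda$. From now on $\Omega$ denotes its subshift, and
\[
u=\lim_{n\to\infty}\tau^{2n}(\mathtt b).\tau^{2n}(\mathtt a)\in\Omega
\]
is the two-sided Rudin--Shapiro word, with the dot preceding position $0$. For $n\geq0$ we have $f(u_n)=(-1)^k\lambda$, where $k$ counts the occurrences of $11$ in the binary expansion of $n$.

Hof, Knill and Simon conjectured that this sequence is not palindromic, and Allouche \cite{Al} and Baake \cite{Ba} proved it. Damanik lists the eigenvalue problem for this model among the open problems of \cite[\S9.4]{Da1}. The closest earlier work is that of Dulea, Johansson and Riklund \cite{DJR1,DJR2}. They studied the trace map, observed numerically states decaying more slowly than exponentially, and conjectured that localization is generic. We prove that localized states exist, however weak the potential is.

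\begin{thm}\label{main}
For every $\lambda\neq0$ the operator $H_u$ has infinitely many eigenvalues. More precisely, it has a set of eigenvalues without isolated points which contains $\max\Sigma$ if $\lambda>0$ and $\min\Sigma$ if $\lambda<0$. Each corresponding eigenfunction satisfies
\[
|\psi(n)|\leq C\exp(-c|n|^\theta),\qquad \theta=\log_2\tfrac{1+\sqrt5}{2}=0.694\ldots,
\]
with constants $C,c>0$ depending on $\psi$.
\end{thm}

The phenomenon is not confined to the orbits of the fixed points of $\tau^2$:

\begin{thm}\label{many}
For every $\lambda\neq0$ there are uncountably many $x\in\Omega$ for which $H_x$ has an eigenvalue.
\end{thm}

We do not prove that $H_u$ has pure point spectrum, and we do not determine the spectral type for generic or almost every $x\in\Omega$.

The proof has two ingredients. The first, in Section~\ref{sec:top}, is a set of inequalities between traces of transfer matrices which holds at $\max\Sigma$ for every $\lambda>0$ and forces the traces to grow. It shows that, after enough applications of $\tau$ and a change of basis, every coupling looks like a strong one. The second, in Section~\ref{sec:tight}, is an analysis of this strong coupling regime, which yields an eigenfunction. In Section~\ref{sec:more} we show that each eigenvalue so obtained is a limit of others.

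\section{Preliminaries}

Conjugating by $\psi(n)\mapsto(-1)^n\psi(n)$ turns $H_x$ with coupling $\lambda$ into $-H_x$ with coupling $-\lambda$. So we assume $\lambda>0$ and put $E_0=\max\Sigma$. A word is \emph{legal} if it is a factor of $u$. For $E\in\reals$ and letters $x,x_1,\ldots,x_k$ put
\[
M(x)=\begin{pmatrix}E-f(x)&-1\\1&0\end{pmatrix},\qquad M(x_1\cdots x_k)=M(x_1)\cdots M(x_k).
\]
With $\Psi_j=(\psi(j-1),\psi(j))^T$, the equation $H_u\psi=E\psi$ reads $\Psi_j=M(u_j)\Psi_{j+1}$. The upper left entry of $M(w)$ is $\det(E-H_w)$, where $H_w$ is the finite tridiagonal matrix with potential given by $w$. Besides elementary facts on finite and periodic operators, we use only the following result.

\begin{theorem}[Lenz \cite{Le}; see also \cite{LTWW}]\label{lenz}
If $E\in\Sigma$, then $|w|^{-1}\log\|M(w)\|\to0$ as $|w|\to\infty$ through legal words.
\end{theorem}

We name the four \emph{blocks of level $n$} as follows:
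\[
(G_n,P_n,Q_n,R_n)=
\begin{cases}
(\tau^n(\mathtt a),\tau^n(\mathtt c),\tau^n(\mathtt b),\tau^n(\mathtt d))& n\text{ odd},\\
(\tau^n(\mathtt b),\tau^n(\mathtt a),\tau^n(\mathtt d),\tau^n(\mathtt c))& n\text{ even}.
\end{cases}
\]
A block and its matrix are denoted by the same symbol. When the level is understood we omit it, and we mark the next level by a prime and the previous level by a subscript minus. For odd $n$,
\begin{equation}\label{blocks}
G'=GP,\qquad P'=GQ,\qquad Q'=RP,\qquad R'=RQ.
\end{equation}
For even $n$ the same holds with the two factors of each product exchanged. Around the origin, $u$ reads $G_n.P_n$ for even $n$ and $P_n.G_n$ for odd $n$.

Let $g,p,q,r$ be the traces of $G,P,Q,R$, and let
\[
\mu=\tr(GR),\qquad \nu=\tr(PQ),\qquad \alpha=\tr(GR^{-1}),\qquad \beta=\tr(PQ^{-1}).
\]
Trace maps for this substitution are known \cite{KN,DJR1,BG}. We need the following form.

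\begin{lemma}\label{tracemap}
At every level, $\alpha=gr-\mu$, $\beta=pq-\nu$ and $\alpha'+\beta'=\alpha\beta$. At every level $n\geq1$,
\begin{gather}
g'=gp-\beta_-,\qquad p'=gq-\alpha_-,\qquad q'=rp-\alpha_-,\qquad r'=rq-\beta_-,\label{t1}\\
\mu'-2=pq(\mu-2)-(q-p)^2,\qquad \nu'-2=gr(\nu-2)-(r-g)^2.\label{t2}
\end{gather}
\end{lemma}

\begin{proof}
Transposition reverses products, so it is enough to treat one parity. In $SL_2(\reals)$ we have $\tr(XY)+\tr(XY^{-1})=\tr X\tr Y$. This gives the first two identities, and the third on taking $X=R^{-1}G$ and $Y=PQ^{-1}$.

For even $n$, the blocks of level $n+1$ are $GQGP$, $RPGP$, $GQRQ$ and $RPRQ$ in terms of level $n-1$. So \eqref{t1} follows from $\tr(XYXZ)=\tr(XY)\tr(XZ)-\tr(YZ^{-1})$. Also
\[
\mu_{n+1}=\tr\big((QG)^2(PR)^2\big),\qquad \nu_{n+1}=\tr\big((PG)^2(QR)^2\big),
\]
while $\mu_n=\tr(QGPR)$ and $\nu_n=\tr(PGQR)$. Thus \eqref{t2} follows from
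\[
\tr(X^2Y^2)=\tr X\tr Y\tr(XY)-(\tr X)^2-(\tr Y)^2+2.\qedhere
\]
\end{proof}

\begin{lemma}\label{positive}
If $E\geq E_0$ and $n\geq1$, then $g_n,p_n,q_n,r_n>0$ and $\mu_n,\nu_n\geq2$.
\end{lemma}

\begin{proof}
If $w$ is legal, the largest eigenvalue of $H_w$ is at most $E_0$, and it increases strictly when $w$ is extended. So it is less than $E_0$, and $M(w)_{11}>0$. If $ww$ is legal, then $0<M(ww)_{11}=M(w)_{11}\tr M(w)-1$, whence $\tr M(w)>0$.

The word $\tau^4(\mathtt a)$ contains $\mathtt{dbaba}$, and $\tau(\mathtt{dba})$ contains $\mathtt{caca}$. The exchange $\mathtt a\leftrightarrow\mathtt d$, $\mathtt b\leftrightarrow\mathtt c$ commutes with $\tau$. Hence the squares of $\mathtt{ba},\mathtt{ca},\mathtt{bd},\mathtt{cd}$ are legal. The images of these four words under $\tau^{n-1}$ are cyclic shifts of the blocks of level $n$, which proves the first claim.

Suppose that all factors of length $L$ of $y\in A^\ints$ are legal. Averaging over the $L$ ways of cutting $\ints$ into intervals of length $L$ gives $H_y\leq E_0+2/L$. All two-letter factors of the periodic words with periods $\tau(\mathtt{ad})=\mathtt{abdc}$ and $\tau(\mathtt{bc})=\mathtt{acdb}$ are legal. So the bound applies, with $L=2^{n-1}$, to the periodic words with periods $G_nR_n$ and $P_nQ_n$. Above the spectrum of a periodic operator, the trace over a period exceeds $2$. Therefore, if $E>E_0$, then $\mu_n,\nu_n>2$ for all large $n$. By \eqref{t2} and downward induction, this holds for all $n\geq1$. Now let $E$ decrease to $E_0$.
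\end{proof}

\section{Traces at the top of the spectrum}\label{sec:top}

At each level put
\[
d=r-g,\quad e=q-p,\quad \sigma=g+r,\quad \Pi=pq-gr,\quad \Lambda=\mu-\nu,\quad S=\beta-\alpha=\Pi+\Lambda.
\]
Expanding by Lemma~\ref{tracemap} gives, at every level $n\geq1$,
\begin{gather}
p'-g'=ge+S_-,\quad e'=pd-ge,\quad d'-e'=\sigma e,\quad d'+e'=(p+q)d,\label{i1}\\
\Pi'=S_-(\sigma'+S_-)+\alpha_-de=S_-(g'+q'+ge)+\beta_-de,\label{i2}\\
\Lambda'=pq\Lambda+(\nu-2)\Pi+d^2-e^2,\label{i3}\\
\beta'=gr\beta+g^2+r^2+\alpha_-^2-2-\alpha_-(gq+rp).\label{i4}
\end{gather}

\begin{proposition}\label{cone}
Let $E\geq E_0$. For all $n\geq1$ we have $\beta_n\geq0$ and
\begin{equation}\tag{$C_n$}
g_n\leq p_n,\qquad 0\leq e_n\leq d_n,\qquad \Pi_n\geq0,\qquad \Lambda_n\geq0.
\end{equation}
At all sufficiently high levels,
\begin{equation}\label{growth}
\alpha<0,\qquad \beta\geq6,\qquad |\alpha'|=|\alpha|\beta+\beta',\qquad \beta'\geq|\alpha_-|\,q'-2.
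\end{equation}
\end{proposition}

\begin{proof}
We have $\alpha_0=\beta_0=2$ and
\[
g_1=(E-\lambda)^2-2,\qquad p_1=q_1=E^2-\lambda^2-2,\qquad r_1=(E+\lambda)^2-2.
\]
The potentials of $G_1R_1$ and $P_1Q_1$ are cyclic shifts of each other, so $\Lambda_1=0$. Hence $S_1=\Pi_1=8\lambda^2$ and $\beta_1=2+4\lambda^2$. Since $E>\lambda$, condition $(C_1)$ holds. From $p_1^2=\nu_1+\beta_1\geq4$ we get $E^2\geq4$ and $\sigma_1\geq4$.

By \eqref{i1}--\eqref{i3} and Lemma~\ref{positive}, $(C_n)$ implies $(C_{n+1})$ provided $S_{n-1}\geq0$ and $\beta_{n-1}\geq0$. So the point is to keep $\beta$ non-negative. Let $m\geq1$ be the least index with $\alpha_m<0$, or $m=\infty$ if there is none.

\smallskip
\noindent\textbf{Step 1}: We show by induction that for $1\leq n\leq m$,
\[
\beta_n\geq2,\quad \alpha_n+\beta_n\leq4,\quad p_n+q_n\geq4,\quad \sigma_{n+1}\geq\sigma_n\geq4,\quad S_{n+1}\geq4S_n.
\]
Work at level $n$. By the induction hypothesis or the initial values, we have $(C_n)$, $\sigma\geq4$ and $S\geq4S_-\geq0$. We may also write $\beta_-=2+v$ with $v\geq0$ and $0\leq\alpha_-\leq2-v$. Then $\alpha+\beta=\alpha_-\beta_-\leq4$, and
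\[
2\beta=S+\alpha_-\beta_-\geq4\beta_--\alpha_-(4-\beta_-)\geq8+4v-(2-v)^2\geq4+6v.
\]
Thus $pq=\nu+\beta\geq4+3v\geq(2+v/2)^2$, and so $p+q\geq4+v$. It follows that
\[
\sigma'=\tfrac12\sigma(p+q)+\tfrac12de-4-2v\geq\sigma+(\sigma-4)(1+v/2)\geq\sigma.
\]

Next we claim that $\Pi'+d^2-e^2\geq4\Pi$. For $n=1$ this holds because $e_1=0$ and $d_1^2=16E^2\lambda^2\geq 32\lambda^2$. For $n\geq2$, \eqref{i2} and \eqref{i1} give
\begin{align*}
\Pi_{n+1}&\geq S_{n-1}(\sigma_{n+1}+S_{n-1})\geq4S_{n-2}(\sigma_n+S_{n-2}),\\
d_n^2-e_n^2&\geq16\,d_{n-1}e_{n-1}\geq4\alpha_{n-2}\,d_{n-1}e_{n-1},
\end{align*}
and the right sides add up to $4\Pi_n$. By \eqref{i3},
\begin{equation}\label{four}
S'\geq pq\Lambda+(\nu+2)\Pi\geq4S,
\end{equation}
which completes the induction. Since $S_1>0$, and $S_n\leq4$ for $n<m$, the index $m$ is finite.

\smallskip
\noindent\textbf{Step 2}: At level $m$, \eqref{four} gives
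\[
2\beta'=S'+\alpha\beta\geq pq\Lambda+\nu\Pi+(gr-\mu)(pq-\nu)=gr\beta-\nu\alpha>0.
\]
Hence $\alpha_{m+1}=\alpha_m\beta_m-\beta_{m+1}\leq-\beta_{m+1}<0$, and $|\alpha_{m+1}|\geq S_{m+1}/2\geq2S_m\geq4$. By \eqref{i4}, $\beta_{m+2}\geq\sigma_{m+1}^2/2-2\geq6$. For $n\geq m+2$ we now obtain inductively $\alpha_n\leq-\beta_n\leq-6$ and, by \eqref{i4},
\[
\beta_{n+1}\geq\alpha_{n-1}^2+|\alpha_{n-1}|r_np_n-2=|\alpha_{n-1}|q_{n+1}-2\geq14.
\]
This proves all the assertions.
\end{proof}

\begin{proposition}\label{asym}
Let $E=E_0$. As the level tends to infinity,
\begin{enumerate}
\item[(i)] $p,q,r\to\infty$, $r=o(\mu)$ and $gr\leq pq=o(\mu)$;
\item[(ii)] $q'\sim rp$, $r'\sim rq$ and $\mu'\sim pq\mu$;
\item[(iii)] $\mu=o(p'qr)$ and $qr=o(p'\mu)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{growth}, $|\alpha|$ grows at least geometrically, $q'\geq p'\geq|\alpha_-|$, and the sequences $1/p$, $1/\beta$ and $q/\beta$ are summable. Since $\mu\geq|\alpha|\geq\beta$, \eqref{t2} gives
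\begin{equation}\label{mu}
\mu'=pq\mu\,\big(1+O(q/\beta)\big).
\end{equation}

Put $z=pq/\mu$. We have $p'q'=grpq+|\alpha_-|(gq+rp+|\alpha_-|)$, $gr\leq pq$ and $\mu\geq|\alpha_-|\beta_-$. Therefore
\[
\frac{p'q'}{pq\mu}\leq z+\frac1{\beta_-}\Big(\frac gp+\frac rq+\frac{|\alpha_-|}{pq}\Big).
\]
Here $g/p\leq1$, and $r/q\leq q_-/p_-\leq q_-$ by \eqref{t1}. Moreover $|\alpha_{n-1}|\leq\alpha_{n-2}^2+\beta_{n-1}\leq p_nq_n+\beta_{n-1}$. So the term added to $z$ is summable. With \eqref{mu} we get $z_{n+1}\leq(1+b_n)z_n+b_n$ for a summable sequence $b_n\geq0$, and so $z_n$ converges. If the limit were positive, then $\mu'\geq c\mu^2$ at high levels. Since $\mu\to\infty$, this would give $\mu_n\geq\exp(c'2^n)$ for some $c'>0$, contrary to Theorem~\ref{lenz} applied to $G_n$ and $R_n$. Thus $z\to0$.

Put $\omega=\beta_-/(rq)\in[0,1)$. At every level $n\geq1$,
\[
0<\frac{g'}{r'}\leq\frac{g/r-\omega}{1-\omega}\leq\frac gr-\omega\Big(1-\frac gr\Big).
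\]
As $g_1<r_1$, this forces $\omega\to0$. So $r'\sim rq$ and $r\to\infty$. Then $r'/\mu'\sim r/(p\mu)$, which gives $r=o(\mu)$.

Since $gr$ and $\beta$ are at most $pq=o(\mu)$, we have
\[
\mu\sim|\alpha|\sim|\alpha_-|\beta_-\leq p'\beta_-=o(p'qr).
\]
In particular $|\alpha|=o(p'r')$, so $q'\sim rp$ by \eqref{t1}. Finally, $p'\geq|\alpha_-|\sim\mu_-$, $\mu\sim p_-q_-\mu_-$ and $qr\sim p_-q_-r_-^2$. Hence $qr/(p'\mu)=O(r_-^2/\mu_-^2)\to0$.
\end{proof}

\section{Tight energies}\label{sec:tight}

We now allow a change of basis $B\in GL_2(\reals)$, replacing each $M(w)$ by $B^{-1}M(w)B$ and each $\Psi_j$ by $B^{-1}\Psi_j$. Once chosen, $B$ is kept fixed when $E$ varies. A matrix $X\in SL_2(\reals)$ with $X_{11}\neq0$ can be written uniquely as
\[
X=\frac1{t_X}\begin{pmatrix}1&-\rho_X\\ \ell_X&w_X-\ell_X\rho_X\end{pmatrix},\qquad w_X=t_X^2.
\]
We call $\ell_X,\rho_X$ the \emph{ends} of $X$ and $w_X$ its \emph{width}. If $j=1-\rho_X\ell_Y\neq0$, multiplication gives the usual Schur complement formulas
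\begin{equation}\label{prod}
t_{XY}=\frac{t_Xt_Y}j,\qquad \ell_{XY}=\ell_X+\frac{w_X\ell_Y}j,\qquad \rho_{XY}=\rho_Y+\frac{w_Y\rho_X}j.
\end{equation}

At a given level, each block occurs in \eqref{blocks} only as a left factor or only as a right factor. Its \emph{inner} and \emph{outer} ends $(i_X,o_X)$ are $(\rho_X,\ell_X)$ in the first case and $(\ell_X,\rho_X)$ in the second. For $X\in\{G,R\}$ and $Y\in\{P,Q\}$,
\begin{equation}\label{trace}
t_Xt_Y\tr(XY)=(1-i_Xi_Y)(1-o_Xo_Y)+w_Xw_Y-w_Xi_Yo_Y-w_Yi_Xo_X.
\end{equation}
We attach to each level the numbers
\[
\Gamma=1-o_Go_P,\qquad \Delta=1-i_Gi_Q,\qquad s=\frac{w_G}\Delta+w_P,\qquad y=\frac{w_R}{w_G}.
\]
Here $\Gamma$ is the value of $j$ for the two blocks meeting at the origin of $u$, and $\Delta$ is its value for the product $P'$. We also put
\[
\varepsilon=\max\Big\{\frac{w_G}{|\Delta|},\frac{w_Q}{|\Delta|},w_P,w_R\Big\},
\]
and we let $D$ be the largest deviation of the eight ends from the model values
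\[
(i_G,o_G)=(1,1),\quad(i_P,o_P)=(0,1),\quad(i_Q,o_Q)=(1,0),\quad(i_R,o_R)=(0,0).
\]

Fix a sufficiently small absolute constant $\delta>0$. We write $U\lesssim V$ if $U\leq CV$, and $U\asymp V$ if $U\lesssim V\lesssim U$. The implied constants, including those in $O(\delta)$, are absolute unless stated otherwise.

\begin{lemma}\label{step}
If $D,\varepsilon\leq\delta$ at some level, then $D'\leq D+2\varepsilon$ and
\begin{gather}
w_G'=c_1w_Gw_P,\quad w_P'=w_Gw_Q/\Delta^2,\quad w_Q'=c_2w_Rw_P,\quad w_R'=c_3w_Rw_Q,\label{widths}\\
\Gamma-\Gamma'=c_4\frac{w_G}\Delta+c_5w_P,\qquad \Delta'-\Gamma'=c_6\frac{w_G}\Delta+c_7w_P,\label{gaps}
\end{gather}
where each $c_i$ is $1+O(\delta)$. If the hypothesis holds at levels $k$ and $k+1$, then
\begin{equation}\label{ratio}
y_{k+2}\asymp y_k^2\Delta_k^2.
\end{equation}
\end{lemma}

\begin{proof}
Write $[X|Y]=o_X+w_Xi_Y/(1-i_Xi_Y)$. By \eqref{blocks} and \eqref{prod}, the pairs $(i,o)$ of $G',P',Q',R'$ are, for either parity,
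\[
([G|P],[P|G]),\quad([Q|G],[G|Q]),\quad([P|R],[R|P]),\quad([R|Q],[Q|R]).
\]
All denominators other than $\Delta$ are $1+O(\delta)$. This gives \eqref{widths} and the bound on $D'$. For \eqref{gaps}, use
\begin{align*}
\Gamma-\Gamma'&=[P|G]\,\frac{w_Gi_Q}{\Delta}+o_G\,\frac{w_Pi_G}{1-i_Pi_G},\\
\Delta'-\Gamma'&=[P|G]\,\frac{w_G(i_Q-i_P)}{\Delta(1-i_Gi_P)}+[G|P]\,\frac{w_P(i_G-i_R)}{(1-i_Pi_G)(1-i_Pi_R)}.
\end{align*}
Finally, \eqref{widths} gives $y'\asymp yw_Q/w_P$ and $w_Q'/w_P'\asymp y\Delta^2w_P/w_Q$. Their product gives \eqref{ratio}.
\end{proof}

We call level $N$ \emph{standard} if $\Delta_N>0$ and $D_N+20\varepsilon_N<\delta$. This is an open condition on $E$. The passage from level $k$ to level $k+1$ is called step $k$. It is \emph{regular} if $\Gamma_{k+1}\geq-s_k/2$, and \emph{tight} if $|\Gamma_{k+1}|\leq s_k/2$.

\begin{lemma}\label{iterate}
Suppose that level $N$ is standard and that steps $N,\ldots,n-1$ are regular. Then $\sum_{k=N}^n\varepsilon_k\leq9\varepsilon_N$, and $D_k\leq D_N+18\varepsilon_N$ for $N\leq k\leq n+1$. At the levels $N\leq k<n$,
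\begin{gather}
\Delta'\geq s/3,\qquad s'\lesssim s\,(\Delta+w_Q/\Delta),\qquad w_G'/(\Delta')^2\lesssim\Delta,\label{reg1}\\
s'\leq s/10,\qquad w_R'\leq w_R/10,\qquad w_Q'/\Delta'\leq4w_R.\label{reg2}
\end{gather}
\end{lemma}

\begin{proof}
Suppose inductively that $\Delta>0$ and $D,\varepsilon\leq\delta$ at level $k<n$. Regularity and \eqref{gaps} give $\Delta'\geq s/3$. Since $w_G\leq\Delta s$ and $w_P\leq s$, \eqref{widths} gives $w_G'\lesssim\Delta s^2$, $w_P'\leq sw_Q/\Delta$ and $w_Q'\leq c_2w_Rs$. As $\Delta$ and $w_Q/\Delta$ are $O(\delta)$, \eqref{reg1} and \eqref{reg2} follow. Now sum the bound $\varepsilon\leq s+w_R+w_Q/\Delta$, using \eqref{reg2} and $s_N\leq2\varepsilon_N$. This shows that $\varepsilon_N+\cdots+\varepsilon_{k+1}\leq9\varepsilon_N$. Since $D'\leq D+2\varepsilon$, the induction continues.
\end{proof}

By \eqref{gaps} and \eqref{reg2}, $\Gamma_k$ decreases strictly along regular steps, and its total decrease after level $k$ is at most $2s_k$. This has two consequences in the situation of Lemma~\ref{iterate}.
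\begin{enumerate}
\item[(A)] If $\Gamma_n>2s_n$, then all later steps are regular and $\lim\Gamma_k>0$.
\item[(B)] If all steps $k\geq N$ are regular, then $\Gamma_\infty=\lim\Gamma_k\geq0$. If moreover $\Gamma_\infty=0$, then $0<\Gamma_{k+1}\leq s_k/5$ for all $k\geq N$.
\end{enumerate}
We call the energy $E$ \emph{tight} if, for some $B$ and $N$, level $N$ is standard and all steps $k\geq N$ are tight. Equivalently, these steps are regular and $\Gamma_\infty=0$.

Let $\varphi=(1+\sqrt5)/2$. Let $\kappa_k$ be the maximum of $2(|t_X|+|t_Y|)/|j|$ over the four products $XY$ formed in step $k$.

\begin{lemma}\label{decay}
Suppose that level $N$ is standard and that steps $N,\ldots,n-1$ are tight. Put $h_k=C_0(s_k+w_{R,k})$, where $C_0$ is a suitable absolute constant. Then
\begin{equation}\label{fib}
h_{k+1}\leq h_kh_{k-1}\qquad(N<k<n),
\end{equation}
and
\begin{equation}\label{kappa}
\kappa_k^2\lesssim\Delta_{k-1}+h_k\qquad\text{whenever }N<k\leq n\text{ and }y_{k-1}\leq1.
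\end{equation}
There are $c>0$ and $k_0$, depending only on $N$ and an upper bound for $y_N$ and $y_{N+1}$, such that
\[
h_k,\ \Delta_k,\ \kappa_k\leq\exp(-c\varphi^k)\quad\text{and}\quad y_k,\ y_{k+1}\leq1\qquad(k_0\leq k\leq n).
\]
\end{lemma}

\begin{proof}
Tightness and \eqref{gaps} give $\Delta_k\leq2s_{k-1}$. So $s_{k+1}\lesssim s_k(s_{k-1}+w_{R,k-1})$ by Lemma~\ref{iterate}, while $w_{R,k+1}\lesssim w_{R,k}w_{R,k-1}$ by \eqref{widths}. This proves \eqref{fib}. As $\delta$ is small, $h_N,h_{N+1}\leq1/2$, and the bounds on $h_k$ and $\Delta_k$ follow.

By \eqref{ratio}, $\log y_{k+2}\leq2\log y_k-c\varphi^k+O(1)$. Since $\varphi^2>2$, this makes $\log y_k$ negative from some index on. If $y_{k-1}\leq1$, then $w_{Q,k}\lesssim w_{G,k}$ by \eqref{widths}. So $\kappa^2\lesssim w_G/\Delta^2+w_P+w_R$ at level $k$, and \eqref{reg1} gives \eqref{kappa}. The bound on $\kappa_k$ follows after adjusting $c$ and $k_0$.
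\end{proof}

\begin{proposition}\label{eigen}
Every tight energy is an eigenvalue of $H_u$, with an eigenfunction satisfying the bound of Theorem~\ref{main}.
\end{proposition}

\begin{proof}
Consider a solution $\Psi_j=(\xi_j,\eta_j)^T$, $0\leq j\leq L$, along a block $X$ of length $L$. The relation $\Psi_0=X\Psi_L$ is equivalent to
\[
\xi_L=t_X\xi_0+\rho_X\eta_L,\qquad \eta_0=\ell_X\xi_0+t_X\eta_L.
\]
So the solution is determined by its \emph{inputs} $(\xi_0,\eta_L)$, which are arbitrary. Let $K_k$ be the least constant such that $\max_j\|\Psi_j\|\leq K_k\max(|\xi_0|,|\eta_L|)$ for all solutions along blocks of level $k$. A solution along a product $XY$ with inputs $(\xi,\eta)$ takes the value
\begin{equation}\label{middle}
\frac1{1-\rho_X\ell_Y}\big(t_X\xi+\rho_Xt_Y\eta,\ \ell_Yt_X\xi+t_Y\eta\big)^T
\end{equation}
at the point where the factors meet. Hence $K_{k+1}\leq\max(1,\kappa_k)K_k$, and $K_k$ is bounded by Lemma~\ref{decay}.

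Let $\Phi_k^+$ be the solution along $u_0\cdots u_{2^k-1}$ with inputs $(1,0)$. Let $\Phi_k^-$ be the solution along $u_{-2^k}\cdots u_{-1}$ with inputs $(0,1)$. Extend each by zero to its half-line. By \eqref{middle}, on each of the two blocks of level $k$ involved, the difference $\Phi_{k+1}^\pm-\Phi_k^\pm$ is given by a solution with inputs of size at most $\kappa_k$. So
\begin{equation}\label{cauchy}
\|\Phi_{k+1}^\pm-\Phi_k^\pm\|_\infty\leq K_k\kappa_k.
\end{equation}
Thus $\Phi_k^\pm$ converges to a solution $\Phi^\pm$ on the half-line. For $|j|>2^k$ it satisfies $\|\Phi^\pm(j)\|\leq C\exp(-c\varphi^k)$, and $\varphi^k=(2^k)^\theta$.

At the origin, $\Phi_k^+(0)=(1,\ell)^T$ and $\Phi_k^-(0)=(\rho,1)^T$, where $\ell\rho=1-\Gamma_k\to1$. So $\Phi^+(0)$ and $\Phi^-(0)$ are non-zero and proportional. After scaling one of them, the two half-line solutions join to form an eigenfunction.
\end{proof}

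\begin{proposition}\label{top}
The energy $E_0$ is tight.
\end{proposition}

\begin{proof}
We first find a standard level. At each high level choose $B$ so that $R=\mathrm{diag}(\gamma,\gamma^{-1})$ with $\gamma>1$. Then $\gamma\sim r$, $i_R=o_R=0$, and
\[
X_{11}=\frac{\gamma\tr(XR)-\tr X}{\gamma^2-1}
\]
for every matrix $X$. Since $\tr(XR)$ equals $\mu,q',r'$ for $X=G,P,Q$, Proposition~\ref{asym} gives
\[
t_G\sim r/\mu,\qquad t_P\sim1/p,\qquad t_Q\sim1/q,\qquad t_R\sim1/r.
\]
These are positive and tend to $0$. From $i_Xo_X=1+w_X-t_X\tr X$ we get $i_Go_G\to1$, $i_Po_P\to0$ and $i_Qo_Q\to0$. After a further diagonal conjugation we may assume $o_G=1$, so that $i_G\to1$.

We have $0<t_Gt_Pg'\leq t_Gt_Pgp\sim gr/\mu\to0$ and $t_Gt_Qp'\sim p'q'/\mu'\to0$. By \eqref{trace}, $i_Gi_Y+o_Y\to1$ for $Y=P,Q$. As $i_Yo_Y\to0$, each pair $(i_Y,o_Y)$ is within $o(1)$ of $(0,1)$ or $(1,0)$. In particular all ends are bounded, and $t_XX=(1,\ell_X)^T(1,-\rho_X)+o(1)$ for each block $X$. Multiplying out the four factors of $G'R'$ gives
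\[
t_Gt_Pt_Qt_R\,\mu'=(1-i_Gi_P)(1-o_Go_Q)+o(1).
\]
The left side tends to $1$. So $i_P\to0$ and $o_Q\to0$, that is, $D\to0$.

Now \eqref{trace} reads $\Delta\,(1+o(1))=t_Gt_Qp'+O(w_G+w_Q)$. By Proposition~\ref{asym}(iii),
\[
\frac{w_G}{t_Gt_Qp'}\sim\frac{qr}{p'\mu}\to0,\qquad \frac{w_Q}{t_Gt_Qp'}\sim\frac{\mu}{p'qr}\to0.
\]
So $\Delta>0$ at high levels and $\varepsilon\to0$. Fix a level $N$ which is standard in its own basis and has all $t_X>0$, and keep this basis at all later levels.

Suppose that steps $N,\ldots,k-1$ are regular. By \eqref{prod}, all $t_X$ are positive at level $k+1$. Apply \eqref{trace} to $G$ and $P$ at that level. The left side is positive by Lemma~\ref{positive}, and the last term on the right is negative. It follows that
\[
\Gamma_{k+1}\geq-w_{G,k+1}\geq-2w_{G,k}w_{P,k}\geq-s_k/2.
\]
So all steps $k\geq N$ are regular. If $\Gamma_\infty>0$, then $\Delta_k\geq\Gamma_\infty$ for $k>N$. The widths tend to $0$, so by \eqref{widths} they would eventually be less than $\exp(-c2^k)$ for some $c>0$. Since $1/t_X$ is an entry of $X$, this contradicts Theorem~\ref{lenz}. Hence $\Gamma_\infty=0$.
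\end{proof}

\section{Infinitely many eigenvalues}\label{sec:more}

The two blocks of level $n$ which meet at the origin of $u$ also meet in the middle of $P_{n+2}$. We now find an eigenfunction concentrated at this second occurrence.

\begin{proposition}\label{limit}
Every tight energy $E_*$ is a limit of tight energies different from $E_*$.
\end{proposition}

\begin{proof}
Take $B$ and $N$ as in the definition of tightness. Let $J$ be a compact interval, with $E_*$ in its interior, on which level $N$ is standard. Consider the set of $E\in J$ at which steps $N,\ldots,n-1$ are tight, and let $I_n$ be its connected component containing $E_*$. By (B), the $I_n$ are nested compact intervals with $E_*$ in their interiors. Their intersection consists of eigenvalues of $H_u$, so it is countable and equals $\{E_*\}$. We take $n$ large, so that $I_n$ lies in the interior of $J$. The constants of Lemma~\ref{decay} are uniform on $J$, and all estimates below are uniform on $I_n$ as $n\to\infty$.

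\smallskip
\noindent\textbf{Step 1}: At one endpoint of $I_n$ we have $\Gamma_n=-s_{n-1}/2$.

In the original basis, $M(x)$ acts on slopes by $z\mapsto1/(E-f(x)-z)$, which is increasing in $z$ and decreasing in $E$. The matrix $M(x)^{-1}$ acts on reciprocal slopes by the same formula. Now $\ell_X$ is the slope of $X(1,0)^T$, and $\rho_X$ is the reciprocal slope of $X^{-1}(0,1)^T$. So, on intervals where they are finite, all ends decrease with $E$ if $\det B>0$, and all increase if $\det B<0$. Hence every $\Gamma_k$ is monotone, in one and the same direction, on any interval where $D_k\leq\delta$. Let $E'$ be the endpoint of $I_n$ towards which these functions decrease.

At $E'$ we have $|\Gamma_k|=s_{k-1}/2$ for some $N<k\leq n$. In fact $k=n$, because tightness of step $k$ would give $|\Gamma_k|\leq2s_k\leq s_{k-1}/5$. Suppose that $\Gamma_n(E')>0$. Then $\Gamma_\infty(E')>0$ by (A). If steps $N,\ldots,k-1$ are regular on the whole segment from $E_*$ to $E'$, then on this segment $\Gamma_{k+1}\geq\Gamma_{k+1}(E')\geq\Gamma_\infty(E')$, so step $k$ is regular there too. By induction $\Gamma_\infty(E_*)\geq\Gamma_\infty(E')>0$, a contradiction.

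\smallskip
\noindent\textbf{Step 2}: We choose a subinterval on which $\Delta_{n+1}$ is small and negative.

Write $s=s_n$, and let $w_X$ denote the widths at level $n+1$. By \eqref{widths} and Lemmas~\ref{iterate} and~\ref{decay},
\begin{equation}\label{e1}
w_G\lesssim\Delta_ns^2=o(s^2),\qquad w_P=o(s),\qquad w_Q\lesssim w_G,\qquad w_R\leq w_G.
\end{equation}
Applying \eqref{widths} twice, with $w_{G,n}\leq\Delta_ns$, and then \eqref{reg1}, we also get
\begin{equation}\label{e2}
\frac{w_G^2w_P}{w_Qs^3}\lesssim\Delta_n\frac{w_{P,n}w_{Q,n}}{w_{R,n}}\asymp\Delta_n\frac{w_{G,n-1}w_{P,n-1}}{\Delta_{n-1}^2}=o(1).
\end{equation}
The function $\zeta=s\Delta_{n+1}/w_G$ is continuous on $I_n$ and positive at $E_*$. At $E'$, Step 1 and \eqref{gaps} give $\Delta_{n+1}=\Gamma_n+O(\delta)s\leq-4s$, so $\zeta<-2$ by \eqref{e1}. Hence there is an interval $J_n\subset I_n$ on which $-2\leq\zeta\leq-1/2$, with endpoints $E^-$ and $E^+$ at which $\zeta=-2$ and $\zeta=-1/2$ respectively. Note that $E_*\notin J_n$.

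\smallskip
\noindent\textbf{Step 3}: On $J_n$, level $n+3$ is standard wherever $\Gamma_{n+3}\geq0$.

On $J_n$ we have $\Delta_{n+1}=o(s)$, so $\Gamma_{n+1}=-(1+O(\delta))s$. Also $w_G/\Delta_{n+1}=s/\zeta$, and $\varepsilon_{n+1}\lesssim s$ by \eqref{e1}. Lemma~\ref{step} does not require $\Delta>0$, and it gives
\[
\Gamma_{n+2}=\big(-1-1/\zeta+O(\delta)\big)s,\qquad \Delta_{n+2}=-(1+O(\delta))s.
\]
Let $\hat w_X$ denote the widths at level $n+2$. By \eqref{widths}, \eqref{ratio}, \eqref{e1} and \eqref{e2},
\begin{equation}\label{e3}
\hat w_P\asymp\frac{w_Qs^2}{w_G}\lesssim s^2,\qquad \hat w_G\asymp w_Gw_P=o(s\hat w_P),\qquad \hat w_Q,\ \hat w_R\lesssim\hat w_G.
\end{equation}
So Lemma~\ref{step} applies again, and this time the terms in $\hat w_P$ dominate in \eqref{gaps}:
\[
\Gamma_{n+3}=\Gamma_{n+2}+O(s^2),\qquad \Delta_{n+3}=\Gamma_{n+3}+(1+O(\delta))\hat w_P.
\]
Wherever $\Gamma_{n+3}\geq0$, we thus have $\Delta_{n+3}\geq\hat w_P/2$, and \eqref{widths} gives $\varepsilon_{n+3}\lesssim\hat w_G=o(s)$. Since $D_{n+3}\leq D_N+18\varepsilon_N+o(1)$, level $n+3$ is standard there.

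\smallskip
\noindent\textbf{Step 4}: The interval $J_n$ contains a tight energy.

Let $Z$ be the set of $E\in J_n$ at which $\Gamma_k\geq0$ for all $k\geq n+3$. At such an energy, level $n+3$ is standard and all later steps are regular. By Step 3 and Lemma~\ref{iterate}, each $\Gamma_k$ is continuous on the set where the preceding conditions hold, so $Z$ is closed. At $E^+$ we have $\Gamma_{n+3}\geq s/2>2s_{n+3}$, so $E^+\in Z$ by (A). At $E^-$ we have $\Gamma_{n+3}<0$, so $E^-\notin Z$.

Let $E_n$ be the point of $Z$ nearest to $E^-$, and suppose that $\Gamma_\infty(E_n)>0$. Then, for some $k$, we have $\Gamma_{n+3},\ldots,\Gamma_k>0$ and $\Gamma_k>2s_k$ at $E_n$. These inequalities persist near $E_n$, so by (A) a neighbourhood of $E_n$ in $J_n$ lies in $Z$. This contradicts the choice of $E_n$. Thus $\Gamma_\infty(E_n)=0$ and $E_n$ is tight. Finally $E_n\to E_*$, because $E_n\in I_n$.
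\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The set of tight energies contains $E_0$ by Proposition~\ref{top}, and it has no isolated points by Proposition~\ref{limit}. By Proposition~\ref{eigen} it consists of eigenvalues whose eigenfunctions decay as stated.
\end{proof}

For a tight energy $E$, let $\psi_E$ be a real normalized eigenfunction. It is unique up to sign, by constancy of the Wronskian. Let $T$ denote the shift.

\begin{lemma}\label{copy}
Let $E_n\to E_*$ be the energies constructed above. There are integers $m_n$ such that $T^{m_n}u\to u$ and, along a subsequence, $\psi_{E_n}(\cdot+m_n)\to\pm\psi_{E_*}$ in $\ell^2(\ints)$.
\end{lemma}

\begin{proof}
We work at $E=E_n$, with the notation of Propositions~\ref{eigen} and~\ref{limit}. Constants may now depend on $\lambda$, $B$, $N$ and $J$, but not on $n$ or $k$. By Lemma~\ref{decay}, $K_k\lesssim1$ for $N\leq k\leq n+1$. Put $W=|t_{G,n+1}/\Delta_{n+1}|$. By \eqref{e1},
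\[
W\asymp s/\sqrt{w_G}\gtrsim\Delta_n^{-1/2}\geq\exp(c\varphi^n),\qquad \kappa_{n+1}\lesssim W.
\]
By \eqref{e3}, Step 3 and (B), the numbers $\kappa_{n+2}^2$, $\kappa_{n+3}^2$, $\Delta_{n+3}$, $h_{n+3}$ and $h_{n+4}$ are all $O(s)$. By \eqref{ratio}, $y_k\leq1$ for all $k\geq n$. So \eqref{fib} and \eqref{kappa}, applied from level $n+3$, give $\kappa_k\leq\exp(-c\varphi^k)$ for all $k\geq n+2$. Therefore $K_k\lesssim W$ for all $k\geq N$, and \eqref{cauchy} gives $\|\Phi^\pm-\Phi_{n+2}^\pm\|_2=o(W)$. The eigenfunction is obtained by joining $\Phi^+$ and $\Phi^-$ with a scaling factor $\asymp1$.

The blocks of level $n+2$ adjacent to the origin are $G_{n+2}$ and $P_{n+2}$. On the first, the solution $\Phi_{n+2}^\pm$ is bounded by \eqref{middle}, so its $\ell^2$ norm is $o(W)$. Let $m_n$ be the midpoint of the second, where $G_{n+1}$ meets $Q_{n+1}$. By \eqref{blocks}, the blocks of level $n$ on either side of $m_n$ are the same as at the origin. Hence $T^{m_n}u\to u$.

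By \eqref{middle}, both coordinates of the solution on $P_{n+2}$ have size $\asymp W$ at $m_n$. These coordinates are the inputs at $m_n$ for the two halves of $P_{n+2}$, and the other two inputs are $0$ and $1$. Apply the argument for \eqref{cauchy} to each half. It shows that, up to an error $o(W)$ in $\ell^2$, the solution consists of the translates to $m_n$ of $\Phi_n^+$ and $\Phi_n^-$, with coefficients of size $\asymp W$.

Finally, $\Phi_n^\pm(E_n)\to\Phi^\pm(E_*)$ in $\ell^2$, by continuity at each fixed level and the uniform bound \eqref{cauchy} for $k<n$. So the eigenfunctions, translated by $m_n$ and divided by $W$, have a subsequence converging in $\ell^2$ to a non-zero limit. This limit solves $H_u\psi=E_*\psi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{many}]
Fix $0<b<\|\psi_{E_0}\|_\infty$. Let $\mathcal Z\subset\Omega\times\Sigma$ be the set of pairs $(T^ju,E)$ with $E$ tight and $|\psi_E(j)|>b$. It is non-empty, and by Lemma~\ref{copy} it has no isolated points. So its closure is perfect, and hence uncountable.

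Let $(x,E)$ lie in this closure. Taking a pointwise limit of translated eigenfunctions, we obtain a solution of $H_x\psi=E\psi$ with $\|\psi\|_2\leq1$ and $|\psi(0)|\geq b$. By Bessel's inequality, a given $x$ admits at most $b^{-2}$ such energies. So uncountably many $x\in\Omega$ occur.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} J.-P. Allouche, Schr\"odinger operators with Rudin--Shapiro potentials are not palindromic, J. Math. Phys. 38 (1997), 1843--1848.

\bibitem{Ba} M. Baake, A note on palindromicity, Lett. Math. Phys. 49 (1999), 217--227.

\bibitem{BG} A. Bovier, J.-M. Ghez, Spectral properties of one-dimensional Schr\"odinger operators with potentials generated by substitutions, Comm. Math. Phys. 158 (1993), 45--66.

\bibitem{Da1} D. Damanik, Gordon-type arguments in the spectral theory of one-dimensional quasicrystals, in: Directions in Mathematical Quasicrystals, CRM Monogr. Ser. 13, Amer. Math. Soc., 2000; arXiv:math-ph/9912005.

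\bibitem{Da2} D. Damanik, Uniform singular continuous spectrum for the period doubling Hamiltonian, Ann. Henri Poincar\'e 2 (2001), 101--108.

\bibitem{DKL} D. Damanik, R. Killip, D. Lenz, Uniform spectral properties of one-dimensional quasicrystals, III. $\alpha$-continuity, Comm. Math. Phys. 212 (2000), 191--204.

\bibitem{DJR1} M. Dulea, M. Johansson, R. Riklund, Localization of electrons and electromagnetic waves in a deterministic aperiodic system, Phys. Rev. B 45 (1992), 105.

\bibitem{DJR2} M. Dulea, M. Johansson, R. Riklund, Trace-map invariant and zero-energy states of the tight-binding Rudin--Shapiro model, Phys. Rev. B 46 (1992), 3296.

\bibitem{EG} B. Eichinger, P. Gohlke, Spectral properties of Schr\"odinger operators associated to almost minimal substitution systems, arXiv:2002.04552.

\bibitem{HVZ} T. Harju, J. Vesti, L. Q. Zamboni, On a question of Hof, Knill and Simon on palindromic substitutive systems, arXiv:1311.0185.

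\bibitem{HKS} A. Hof, O. Knill, B. Simon, Singular continuous spectrum for palindromic Schr\"odinger operators, Comm. Math. Phys. 174 (1995), 149--159.

\bibitem{KN} M. Kol\'a\v{r}, F. Nori, Trace maps of general substitutional sequences, Phys. Rev. B 42 (1990), 1062.

\bibitem{Le} D. Lenz, Singular spectrum of Lebesgue measure zero for one-dimensional quasicrystals, Comm. Math. Phys. 227 (2002), 119--130.

\bibitem{LTWW} Q.-H. Liu, B. Tan, Z.-X. Wen, J. Wu, Measure zero spectrum of a class of Schr\"odinger operators, J. Stat. Phys. 106 (2002), 681--691.

\bibitem{PEF} C. Puelz, M. Embree, J. Fillman, Spectral approximation for quasiperiodic Jacobi operators, arXiv:1408.0370.

\end{thebibliography}

\end{document}
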